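\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathfrak X}
\newcommand{\UU}{\mathbf U}
\newcommand{\one}{\mathbf 1}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\RI}{R_{\mathrm I}}
\newcommand{\RII}{R_{\mathrm{II}}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

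\begin{document}

\title[A limiting Kuznetsov formula for the Asai L-function]{Unitary Base Change and the Asai L-function: A limiting Kuznetsov formula in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{trace formula, beyond endoscopy}

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields. We average the Kuznetsov formula of $GL_n(E)$ against the coefficients of the Asai L-function, over a range of length $X$. We prove that the result is the Kuznetsov formula of the quasi-split unitary group in $n$ variables, with error $O(X^{-M})$ for every $M$, and we identify the cuspidal and continuous contributions separately. This holds for all $n$ and all Schwartz test functions.

Herman treated $n=2$ in level one, for real quadratic fields of prime discriminant and class number one. The place of Zagier's exponential sum identity in his argument is taken by an exact identity between two complete geometric sums, degenerate Bruhat cells included.
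\end{abstract}
\maketitle

\section{Introduction}

Langlands \cite{L} proposed to detect functorial lifts by weighting a trace formula with the coefficients of an L-function. As the length of the sum grows, only the representations whose L-function has a pole should survive, and the limit should be a trace formula for another group. With the Kuznetsov formula of $GL_2$ this was done for the symmetric square by Venkatesh \cite{V}, and for the Rankin-Selberg and Asai L-functions by Herman \cite{H1}, \cite{H}.

The main theorem of \cite{H} concerns forms of level one over $\Q(\sqrt D)$, where the discriminant $D>0$ is prime and the class number is one. It states that the Asai average of the Kuznetsov formula equals, up to $O(X^{-M})$, the Kuznetsov formula over $\Q$ of level $D$ and character $\chi_D$. The cusp forms produce the cusp forms over $\Q$ other than Maass's theta forms. The Eisenstein series produce the theta forms and the continuous spectrum.

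In this paper we prove such a formula for $GL_n$, for every $n$. The quadratic extension $E/F$ of number fields is arbitrary, as are the level and the archimedean test function. The limit is the Kuznetsov formula of the quasi-split unitary group $U$ in $n$ variables. The precise statement is Theorem \ref{main}.

\section{Setup of the problem}

For a cuspidal representation $\Pi$ of $GL_n(\A_E)$ and a large finite set $S$ of places, write $L^S(s,\Pi,\mathrm{Asai})=\sum_{\mathfrak m}a_\Pi(\mathfrak m)\mathbb N(\mathfrak m)^{-s}$. Let $K'_\Pi(f')$ be the term of $\Pi$ in the Kuznetsov formula with test function $f'$, and let $w$ be a smooth cutoff. We study
\begin{equation}\label{eq:intro}
\frac1X\sum_{\mathfrak m}w\Big(\frac{\mathbb N(\mathfrak m)}X\Big)\Big(\sum_\Pi\overline{a_\Pi(\mathfrak m)}\,K'_\Pi(f')+\text{continuous spectrum}\Big).
\end{equation}
The Asai L-function has a pole when $\Pi$ is a base change from $U$. So \eqref{eq:intro} should tend to the Kuznetsov formula of $U$, for a test function built from $f'$ place by place.

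Two difficulties arise for general $n$. The Kloosterman sums of the long Weyl element are too complicated to compare by evaluating them. Moreover, the intermediate Bruhat cells contribute main terms, so a comparison of the long element alone would not be enough. We avoid both difficulties by transforming the whole geometric sum at once.

\section{Relation to other papers on base change and the trace formula}

The continuation of the Asai L-function is known through integral representations \cite{A}, \cite{F1}. Base change from $U$ and its image are known through descent \cite{GRS} and endoscopy \cite{Mok}. We do not claim these as new, and we do not use any global base change theorem. Our result is the identity of trace formulas.

Flicker \cite{F2} proposed to compare the Kuznetsov formula of $U$ with a relative trace formula for $GL_n(E)/GL_n(F)$. For $n=2$ this is Ye's comparison \cite{Y}, which rests on the identity of Zagier \cite{Z}. For $n=3$ the fundamental lemma is due to Jacquet \cite{J} and Mao \cite{M}; see also \cite{Liu}. Coutens \cite{Co} gives a spectral transfer at finite places for all $n$. Mao and Wan \cite{MW} prove the fundamental lemma for regular orbits in the parallel comparison for Shalika periods. We need the equality of the two complete global sums in Flicker's comparison, and we know of no earlier proof of it for general $n$.

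The idea of deriving a relative trace identity from descent belongs to Mao and Rallis \cite{MR}, who treated the metaplectic group. We follow it, using a unitary form of the space of symplectic forms studied by Jacquet and Rallis \cite{JR}. Lemma \ref{exchange} is a version of the root exchange of Ginzburg, Rallis and Soudry \cite{GRS}. Related model transitions for single representations appear in Morimoto's work \cite{Mo}, which follows Lapid and Mao. Section \ref{sec:res} uses Flicker's unfolding \cite{F1}, which was applied to non-cuspidal functions in \cite{BCZ}. It also uses the device of Jacquet, Piatetski-Shapiro and Shalika for prescribing the restriction of a Whittaker function.

\section{Details of the paper}

Section \ref{sec:pre} fixes notation and Section \ref{sec:main} states the results. In Section \ref{sec:res}, Poisson summation turns the average into a sum over $GL_n(E)/GL_n(F)$. In Section \ref{sec:alg} we introduce a space $Y$ with an action of the unitary group in $2n$ variables, and two chains of unipotent subgroups with a common first term. Section \ref{sec:move} carries geometric sums on $Y$ along the chains. Section \ref{sec:ends} shows that one chain ends at $GL_n(E)/GL_n(F)$ and the other at the Kuznetsov formula of $U$. Hecke operators are treated in Section \ref{sec:hecke}, and the pieces are combined in Section \ref{sec:all}. Section \ref{sec:cont} separates the cuspidal and continuous contributions.

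\section{Preliminaries}\label{sec:pre}

Fix $n\ge2$ and put $m=\lfloor n/2\rfloor$, $r=n-m$ and $i'=n+1-i$. Let $\A$ be the adeles of $F$ and $\psi$ a nontrivial character of $F\bs\A$. Fix $\delta\in E^\times$ with $\bar\delta=-\delta$. For even $n$, let $\mu$ be a unitary Hecke character of $E$ that restricts to the quadratic character of $E/F$. For odd $n$, let $\mu=1$. A place of $F$ is \emph{good} if it is finite and $E$, $\psi$, $\mu$ are unramified there. It may divide $2$.

For a group $R$ over $F$, $[R]$ is the quotient of $R(\A)$ by $R(F)$, taken on the side on which the integrand is invariant. In local arguments we write $R$, $E$, $\OO$ for $R(F_v)$, $E\otimes F_v$, $\OO_v$. Unipotent groups and their quotients carry Tamagawa measures, factored into local measures compatibly with Fubini's theorem. At good places the integral points of the groups $G,U,N,N'$ below have volume one, as do the maximal compact subgroups of $H$.

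We write $\Sc$ for Schwartz spaces and $\one$ for the characteristic function of the integral points. Groups act on functions by $g\Psi(x)=\Psi(g^{-1}x)$. Schwartz functions extend from locally closed smooth subvarieties, and integration along the fibres of a surjective submersion is surjective on Schwartz spaces \cite{AG}.

\subsection{The groups}
Let $G$ be $GL_n(E)$, viewed over $F$, with diagonal torus $T'$ and upper unipotent subgroup $N'$. Let $U\subset G$ be the unitary group of
$$(x,y)=\sum_i(-1)^ix_i\overline{y_{i'}}.$$
Put $N=N'\cap U$ and $T=T'\cap U=\{t:t_i\overline{t_{i'}}=1\}$. Let $\Delta$ be the modulus character of $TN$. The map $\mathsf e:e_i\mapsto e_{i+1}$, with $e_{n+1}=0$, lies in $\Lie U$. Hence $\ell(u)=\tr(\mathsf eu)=\sum u_{i,i+1}$ is $F$-valued on $N$. Put $\psi_N=\psi\circ\ell$ and $\psi_{N'}=\psi\circ\Tr_{E/F}\circ\ell$.

Let $\XX$ be the variety of antilinear involutions of $E^n$. The group $G$ acts on it by conjugation, transitively on rational points by Hilbert's Theorem 90. Define $\tau,a_t\in\XX$ by
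$$\tau e_i=(-1)^ie_i,\qquad a_te_i=t_{i'}e_{i'}\quad(t\in T).$$
Then $a_t\tau$ runs over the antidiagonal elements of $U$. The stabilizer $H$ of $\tau$ is $GL_n$ over $F$, in the basis $\delta^ie_i$. Let $Z$ be its centre and $N_H=N'\cap H$. In that basis $\psi_{N'}(u)=\psi(\Tr\sum u_{i,i+1}/\delta)$, which is trivial on $N_H(\A)$.

Put $\mu_T(t)=\mu(t_1\cdots t_m)$, and define $\Nm:T'\to T$ by $\Nm(t)_i=t_i/\overline{t_{i'}}$. Then $\mu_T\circ\Nm=\mu\circ\det$. At a good place, the base change map $b:\HH(G)\to\HH(U)$ of spherical Hecke algebras is given on Satake transforms by
$$\widehat{b(h)}(\chi)=\hat h\big((\chi\mu_T)\circ\Nm\big).$$
For automorphic representations $\pi$ of $U$ and $\Pi$ of $G$, write $\pi\mapsto\Pi$ if, for almost all $v$, we have $\tr\pi_v(b(h))=\tr\Pi_v(h)$ for all $h$.

\subsection{The geometric sums}
For $f\in\Sc(U(\A))$ and $\Phi\in\Sc(\XX(\A))$ put
\begin{align*}
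K(f)&=\int_{[N]^2}\sum_{\gamma\in U(F)}f(u_1\gamma u_2)\psi_N(u_1u_2)\,du_1du_2,\\
I(\Phi)&=\int_{[N']}\sum_{x\in\XX(F)}\Phi(uxu^{-1})\psi_{N'}(u)\,du.
\end{align*}
The Kuznetsov formula of $U$ reads $K(f)=\sum_\pi K_\pi(f)+K_{\rm cont}(f)$, where $K_\pi$ is the contribution of the $\pi$-isotypic part of the discrete spectrum. The local Kloosterman integrals are
$$O(t,f)=\int_{N^2}f(u_1a_t\tau u_2)\psi_N(u_1u_2)\,du_1du_2,\qquad O(t,\Phi)=\int_{N'}\Phi(ua_tu^{-1})\psi_{N'}(u)\,du.$$
We say that $\Phi$ and $f$ \emph{match} if $O(t,f)=\mu_T(t)O(t,\Phi)$ for all $t\in T$.

\subsection{The Asai average}
Let $\Sc[G]$ be the space of smooth functions on $Z(\A)G(F)\bs G(\A)$ all of whose derivatives decrease rapidly. Put $W\varphi(x)=\int_{[N']}\varphi(ux)\psi_{N'}(u)\,du$. For $f'\in\Sc(G(\A))$ the Poincar\'e series
$$\varphi_{f'}(x)=\int_{[N']}\int_{Z(\A)}\sum_{\gamma\in G(F)/Z(F)}f'(uz\gamma x)\psi_{N'}(u)\,dz\,du$$
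lies in $\Sc[G]$, and $W\varphi_{f'}(1)$ is the Kuznetsov formula of $G/Z$. For cuspidal $\Pi$, let $\varphi_\Pi$ be the projection of $\varphi=\varphi_{f'}$ to $\overline\Pi$, so that $K'_\Pi(f')=W\varphi_\Pi(1)$. The sum $\varphi_{\rm cusp}=\sum\varphi_\Pi$ converges in $\Sc[G]$, because on cusp forms of a fixed level the topology is given by Sobolev norms. Put $\varphi_{\rm cont}=\varphi-\varphi_{\rm cusp}$.

Let $S$ be any finite set of places containing the archimedean ones. Let $w\in C_c^\infty(0,\infty)$ have integral one. Write $\varepsilon_k$ for the row $(0,\dots,0,1)$ of length $k$. Define
\begin{equation}\label{eq:AX}
A_X(\varphi)=\frac1X\int_{N_H(\A^S)\bs H(\A^S)}W\varphi(h)\,\one(\varepsilon_nh)\,w\Big(\frac1{X|\det h|}\Big)dh,
\end{equation}
where the image of the integral points has volume one. This is a finite sum of Fourier coefficients with indices in $F$. If $S$ is large enough, then $A_X(\varphi_{f'})$ is \eqref{eq:intro}, by the unramified computation in \cite{F1}. For $n=2$, $F=\Q$, $S=\{\infty\}$ and level one, the integral is a sum over $h=\diag(jk,j)$. It is then the average in \cite{H} of the $k$-th coefficient against $X^{-1}w(j^2k/X)$.

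\section{Explicit main result}\label{sec:main}

\begin{theorem}\label{main}
Let $E/F$, $n\ge2$ and $S$ be arbitrary. Let $f'=\otimes f'_v\in\Sc(G(\A))$ and $\varphi=\varphi_{f'}$. There is $f=\otimes f_v\in\Sc(U(\A))$ such that, for every $w$, every $M>0$ and $X\ge1$,
\begin{equation}\label{eq:main}
A_X(\varphi)=K(f)+O(X^{-M}).
\end{equation}
Each $f_v$ is obtained from $f'_v$ by a local construction, and $f_v=b(f'_v)$ if $v\notin S$ is good and $f'_v$ is spherical. The formula splits as follows.
\begin{enumerate}
\item \{Cuspidal contribution\}
$$A_X(\varphi_{\rm cusp})=\sum_{\Pi\ \rm cuspidal}\ \sum_{\pi\mapsto\Pi}K_\pi(f)+O(X^{-M}),$$
and the same holds for each $\Pi$ separately.
\item \{Continuous contribution\}
$$A_X(\varphi_{\rm cont})={\sum_\pi}'K_\pi(f)+K_{\rm cont}(f)+O(X^{-M}),$$
where the sum is over the discrete $\pi$ that do not occur in (1).
\end{enumerate}
The implied constants do not depend on $X$.
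\end{theorem}

For large $S$, part (1) gives
$$\overline{\mathrm{Res}_{s=1}L^S(s,\Pi,\mathrm{Asai})}\;K'_\Pi(f')=\sum_{\pi\mapsto\Pi}K_\pi(f).$$
In particular a pole forces $\Pi$ to be a base change. The uniformity hypothesis used in \cite{H} to isolate one representation is not needed.

The theorem rests on the following comparison. Parts (a) and (b) supply the test function. Part (c) is the essential one: the hypothesis concerns only the open cell, while the conclusion includes all cells.

\begin{theorem}\label{comp}
\begin{enumerate}
\item[(a)] At every place, each $\Phi_v\in\Sc(\XX)$ matches some $f_v\in\Sc(U)$, and conversely.
\item[(b)] At a good place, $h*\one$ matches $b(h)$ for all $h\in\HH(G)$.
\item[(c)] If $\Phi=\otimes\Phi_v$ and $f=\otimes f_v$ match at every place, then $I(\Phi)=K(f)$.
\end{enumerate}
\end{theorem}

\section{The residue at $s=1$}\label{sec:res}

Put $\PP(\varphi)=\int_{[H/Z]}\varphi(h)\,dh$.

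\begin{prop}\label{residue}
There is an operator $\varphi\mapsto\varphi^\flat$, which is a product over $v\in S$ of iterated integrals of right translations by $G(F_v)$, such that
$$A_X(\varphi)=\PP(\varphi^\flat)+O(X^{-M})\qquad\text{for all }\varphi\in\Sc[G].$$
\end{prop}

\begin{proof}
Let $D(s)$ be the integral in \eqref{eq:AX}, without the factor $1/X$ and with $|\det h|^s$ in place of $w$. We will show that $D(s)-\PP(\varphi^\flat)/(s-1)$ is entire, of polynomial growth in vertical strips. Mellin inversion and a shift of contour then give the proposition.

We use the basis $\delta^ie_i$. Embed $GL_k$ in the upper left corner of $H$, and let $P_k\subset GL_k$ be the stabilizer of $\varepsilon_k$. Write $P_{k+1}=V_kGL_k$ with $V_k\cong\mathbb G_a^k$. Let $N'_k\subset N'$ consist of the matrices whose first $k$ columns are those of the identity. Define $W_k$ like $W$, with $N'_k$ in place of $N'$. Define $W_k^0$ in the same way, omitting $u_{k,k+1}$ from the character. Fourier expansion in column $k+1$ gives
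\begin{equation}\label{eq:four}
\int_{[V_k]}W_{k+1}\varphi(ux)\,du=W^0_k\varphi(x)+\sum_{\gamma\in P_k(F)\bs GL_k(F)}W_k\varphi(\gamma x).
\end{equation}

\emph{The local operators.} For a row $\xi\in F_S^k$ with $\xi_k$ invertible, let $q_k(\xi)\in GL_k(F_S)$ be the identity matrix with its last row replaced by $\xi$. Fix factorizable, nonnegative, nonzero functions $\rho_k\in C_c^\infty(F_S^{k-1}\times F_S^\times)$. For $k<n$ and a column $y\in F_S^k$, let $u_k(y)$ be the unipotent matrix with $\delta y/2$ above the diagonal in column $k+1$. With $\mathsf R$ denoting right translation, put
$$\mathcal A_k\varphi=\int_{F_S^k}\mathsf R(u_k(y))\Big(\int_{F_S^k}\psi(\xi y)\rho_k(\xi)|\xi_k|^{1-s}\,\mathsf R(q_k(\xi))^{-1}\varphi\,d\xi\Big)dy,$$
with self-dual measures. The inner integral is a Schwartz function of $y$. Suppose a continuous functional $\Lambda$ satisfies $\Lambda\circ\mathsf R(u_k(y))=\psi(-\eta y)\Lambda$. Then Fourier inversion gives
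\begin{equation}\label{eq:inv}
\Lambda(\mathcal A_k\varphi)=\rho_k(\eta)|\eta_k|^{1-s}\Lambda\big(\mathsf R(q_k(\eta))^{-1}\varphi\big),
\end{equation}
which is zero for $\eta$ outside the support of $\rho_k$, and in particular for $\eta=0$. For $\xi\in\A^n$ put
$$\varphi_s(x,\xi)=\one(\xi^S)\rho_n(\xi_S)|\xi_{S,n}|^{1-s}\,(\mathcal A_{n-1}\cdots\mathcal A_1\varphi)\big(xq_n(\xi_S)^{-1}\big).$$
This is an entire family of Schwartz functions, whose seminorms grow polynomially in vertical strips.

Let $h\in H(\A)$. We evaluate $W_1\varphi_s$ and $W_j^0\varphi_s$ at $(h,\varepsilon_nh)$. Put $h_n=h_S$, and write successively $h_kq_k(\varepsilon_kh_k)^{-1}\in V_{k-1}h_{k-1}$ with $h_{k-1}\in GL_{k-1}$. The factor in $V_{k-1}$ is absorbed by left invariance. Then \eqref{eq:inv} applies for $k=n-1,n-2,\dots$ with $\eta=\varepsilon_kh_k$. The one exception is that for $W_j^0$ we have $\eta=0$ at $k=j$. Therefore
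\begin{equation}\label{eq:van}
\begin{aligned}
W_j^0\varphi_s(h,\varepsilon_nh)&=0\qquad(1\le j<n),\\
W_1\varphi_s(h,\varepsilon_nh)&=\varrho(h_S)|\det h_S|^{1-s}\,W\varphi(h^S)\one(\varepsilon_nh^S).
\end{aligned}
\end{equation}
Here $\varrho\big(uq_1(\xi^1)\cdots q_n(\xi^n)\big)=\prod\rho_k(\xi^k)$ for $u\in N_H(F_S)$, and $\varrho=0$ off this open set. We scale $\rho_n$ so that $\int_{N_H\bs H}\varrho(h)|\det h|\,dh=1$.

\emph{Unfolding.} Put
$$Z_k(s)=\int_{P_k(F)(N'_k\cap H)(\A)\bs H(\A)}W_k\varphi_s(h,\varepsilon_nh)|\det h|^s\,dh.$$
We claim that this converges absolutely for $\sigma=\Re s>n$. Write $h=p\prod_{i=k}^n\diag(z_i1_i,1_{n-i})\kappa$, with $p\in[P_k]$, $z_i\in\A^\times$ and $\kappa$ in a maximal compact subgroup. The measure carries the factor $|\det p|^{k-1-n}\prod|z_i|^{-i(n-i)}$. For every $A$,
$$|W_k\varphi_s(h,\varepsilon_nh)|\le\phi(z_k,\dots,z_n)\big(1+|\det h|\,|z_n|^{-n}\big)^{-A},$$
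with $\phi$ a Schwartz function on $\A^{n-k+1}$. The decay in $z_i$ for $i<n$ comes from smoothness along the root group $(i,i+1)$, and the decay in $z_n$ from the second variable. The last factor comes from the rapid decay of $\varphi_s$, since $\varepsilon_nuh=\varepsilon_nh$ has height $|z_n|$ for all $u\in N'(\A)$. If $k\ge2$, integration over $p$ leaves the integral of $\phi$ against $|z_n|^{n\sigma}\prod_{i<n}|z_i|^{i(i-k+1)}$. If $k=1$, the exponents are $i(\sigma-n+i)$. All exponents exceed $1$, which proves the claim.

By \eqref{eq:four} and \eqref{eq:van},
$$D(s)=Z_1(s)=\dots=Z_n(s)=\int_{[H]}\sum_{0\ne\xi\in F^n}\varphi_s(h,\xi h)|\det h|^s\,dh.$$
Note that $\varphi_s(h,0)=0$. Apply Poisson summation in $\xi$ on the region $|\det h|\le1$. The region $|\det h|\ge1$ and the nonzero frequencies give entire functions, bounded in vertical strips by seminorms of $\varphi_s$. The zero frequency gives
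$$\frac c{s-1}\,\PP\Big(\int_{\A^n}\varphi_s(\cdot,\xi)\,d\xi\Big),$$
where $c>0$ depends only on the measures. So we take $\varphi^\flat=c\int\varphi_1(\cdot,\xi)\,d\xi$.
\end{proof}

The same operator acts on $\Sc(G(\A))$, and $\varphi_{f'}^\flat=\varphi_{f'^\flat}$. Since $G(F)/H(F)=\XX(F)$, we obtain
\begin{equation}\label{eq:Phi}
\PP(\varphi_{f'}^\flat)=I(\Phi),\qquad\Phi_v(g\tau g^{-1})=\int_Hf_v'^\flat(gh)\,dh.
\end{equation}
If $v\notin S$ is good and $f'_v$ is spherical, then $\Phi_v=f'_v*\one$.

\section{Algebraic lemmas}\label{sec:alg}

Let $D$ be the Hermitian plane with an orthogonal basis $d_1,d_2$ of lengths $1,-1$. Let $\iota$ be the antilinear map exchanging $d_1$ and $d_2$. Let $\UU$ be the unitary group of $V=E^n\otimes D$. Let $Y$ be the variety of antilinear involutions $\sigma$ of $V$ for which the bilinear form
$$\langle x,y\rangle_\sigma=(x,\sigma y)$$
is alternating. The group $\UU$ acts on $Y$ by conjugation, written $g\cdot\sigma$. Over $\overline F$, $\UU$ is $GL_{2n}$ and $Y$ is the variety of all symplectic forms. We check algebraic statements there. Orbits of unipotent groups on affine varieties are closed, and unipotent groups have trivial Galois cohomology. So the statements about orbits below also hold for rational points.

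Put $\sigma_*=\tau\otimes\iota$ and $\sigma_t=a_t\otimes\iota$. These lie in $Y$. For a basis $d,d'$ of $D$ put $x_i=e_i\otimes d$ and $y_i=e_i\otimes d'$. Let $\sX$ and $\sY$ be the spans of the $x_i$ and of the $y_i$. The only nonzero pairings for $\sigma_t$ are $c_i=\langle x_i,y_i\rangle$, and $c_i$ is a constant times $t_i^{-1}$.

Let $P_0$ be the stabilizer of the flag $E^i\otimes D$, where $E^i=\langle e_1,\dots,e_i\rangle$. Let $R_0$ be its unipotent radical. By the Gram-Schmidt process, $(u,t)\mapsto u\cdot\sigma_t$ identifies $R_0\times T$ with the open subset of $Y$ where the Pfaffians on all the $E^i\otimes D$ are nonzero.

\subsection{The two chains}
Let $E_{z,z'}$ be the matrix unit that sends the basis vector $z'$ to $z$. A strict partial order $\prec$ on the basis defines the unipotent group $1+\langle E_{z,z'}:z\prec z'\rangle$. Given integers $\lambda_1,\dots,\lambda_n$ with $\lambda_{j+1}-\lambda_j\in\{0,1\}$, we use the order
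$$x_1\prec\dots\prec x_n,\qquad y_1\prec\dots\prec y_n,\qquad x_i\prec y_j\iff i<\lambda_j,\qquad y_j\prec x_i\iff\lambda_j<i.$$
Nothing lies between $x_i$ and $x_{i+1}$, or between $y_j$ and $y_{j+1}$. So $\ell(u)=\tr((\mathsf e\otimes1)u)$ is a homomorphism on the resulting group. The choice $\lambda_j=j$ gives $R_0$. Both chains begin there.
\begin{enumerate}
\item[(I)] Take $d=d_1+d_2$, $d'=d_2$ and $\lambda_j=j+k$, for $k=0,\dots,n$. Call the last group $\RI$.
\item[(II)] Take $d=d_1$ and $d'=d_2$. For $i=1,\dots,r-1$, and within this for $j=i,i-1,\dots,1$, perform the following step: raise $\lambda_j$ from $i$ to $i+1$, and lower $\lambda_{j'}$ from $i'$ to $i'-1$. The last group $\RII$ has $\lambda_j=r$ for $j\le r$ and $\lambda_j=m+1$ for $j>r$.
\end{enumerate}
The groups in (I) are the unipotent radicals attached to the self-dual flags $E^l\otimes d+E^{l-k}\otimes D$. The orders in (II) are reversed by $x_i\mapsto x_{i'}$, $y_j\mapsto y_{j'}$. Hence all these groups, and $\ell$, are defined over $F$. At good places the groups are smooth over $\OO$.

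Let $R,R^+$ be consecutive groups in a chain. Put $R^0=R\cap R^+$, $C=R/R^0$ and $B=R^+/R^0$. The union of the two orders is again an order, obtained by putting the changing $\lambda_j$ at the intermediate half-integers. The relations lost or gained are covering relations in it. So $R^0$ contains the derived group of $RR^+$, the groups $B$ and $C$ are vector groups, and
$$\{c,b\}=\ell(c^{-1}bc)-\ell(b)$$
is a bilinear pairing on $C\times B$.

In (II), the gained units $E_{x_i,y_j}$ and $E_{y_{j'},x_{i'}}$ pair to $\pm1$ with the lost units $E_{y_j,x_{i+1}}$ and $E_{x_{i'-1},y_{j'}}$, respectively. The pairing is perfect. In (I), let $b_j$ ($j\le n-k$) be the coordinate of $E_{x_{j+k},y_j}$, and let $\gamma_j$ ($j<n-k$) be that of $E_{y_j,x_{j+k+1}}$. The pairing is $\sum\gamma_j(b_j-b_{j+1})$. It identifies $C$ with the space of linear forms $\sum\beta_jb_j$ such that $\sum\beta_j=0$.

In both chains the lost relations hold in $R_0$ and the gained ones do not. Hence
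\begin{equation}\label{eq:C}
(R\cap R_0)/(R^+\cap R_0)=C.
\end{equation}

\begin{lemma}\label{orbit}
Let $R$ belong to either chain. Then $R\cap R_0$ acts simply transitively on $R\cdot\sigma_t$, and $\ell$ vanishes on the stabilizer of $\sigma_t$ in $R$.
\end{lemma}

\begin{proof}
A relation of $R$ that fails in $R_0$ is either $x_i\prec y_j$ with $j\le i<\lambda_j$, or $y_j\prec x_i$ with $\lambda_j<i\le j$. Since $\lambda$ is nondecreasing, we then also have $x_j\prec y_i$, or $y_i\prec x_j$, respectively. The corresponding elements
$$c_jE_{x_i,y_j}+c_iE_{x_j,y_i},\qquad c_iE_{y_j,x_i}+c_jE_{y_i,x_j}$$
lie in the Lie algebra of the stabilizer and are killed by $\ell$. They span a complement to $\Lie(R\cap R_0)$ in $\Lie R$. As $R_0$ acts freely, they span the Lie algebra of the stabilizer. The orbit of $R\cap R_0$ is then open and closed in the orbit of $R$.
\end{proof}

\subsection{The end of the second chain}
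Use the basis of (II), and let $U\subset\UU$ act on $\sY$ and fix $\sX$. Define groups $Q^0\subset Q$ by the orders in which $x_1\prec\dots\prec x_n$, the $y_j$ are mutually incomparable, and for all $j$
\begin{align*}
Q:&\quad x_i\prec y_j\iff i\le m,&&y_j\prec x_i\iff i>r,\\
Q^0:&\quad x_i\prec y_j\iff i<r,&&y_j\prec x_i\iff i>m+1.
\end{align*}
Put $J=Q\rtimes U$ and $Q^1=Q\cap\RII$. Then $\RII=Q^1\rtimes N$, and $J$ normalizes $Q^0$ and $\ell|_{Q^0}$. For odd $n$ we have $Q^0=Q^1=Q$. For even $n$, the $\sY$-component of $qx_{m+1}$ identifies $Q/Q^0$ with $E^n$. In that case $Q/\ker(\ell|_{Q^0})$ is the Heisenberg group of $E^n$, and $Q^1/Q^0$ is the Lagrangian $E^m$. Note that $\sigma_t=(a_t\tau)\cdot\sigma_*$.

\begin{lemma}\label{stab}
If $\sigma\in Qg\cdot\sigma_*$ with $g\in U$, then the $\sY$-component of $\sigma x_1$ is $-gy_1$. The stabilizer $J_*$ of $\sigma_*$ in $J$ satisfies $Q^0J_*=\RII$ and $\ell(J_*)=0$. Moreover $Q^0(Q\cap J_*)=Q^1$.
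\end{lemma}

\begin{proof}
For $i\le r$, the group $Q$ moves $x_i$ only by earlier $x$'s. It moves $\sY$ only by $\sX$. So for $i\le r$ the $\sY$-component of $\sigma x_i$ lies in $(-1)^ig(y_i+\langle y_1,\dots,y_{i-1}\rangle)$. This gives the first claim, and shows that $J_*$ projects into $N$. It projects onto $N$: for $u\in N$, the element of $\RII$ acting by $\tau u\tau$ on $\sX$ and by $u$ on $\sY$ fixes $\sigma_*$, and $\ell$ vanishes on it.

The form of $\sigma_*$ pairs $x_i$ only with $y_{i'}$. So an element of $\Lie(Q\cap J_*)$ has zero diagonal blocks. Its other entries are subject only to the conditions that the entry at $(x_i,y_j)$ equals that at $(x_{j'},y_{i'})$, and likewise for the transposed positions. Thus it is supported on the positions $(x_i,y_j)$ and $(y_i,x_j)$ with $i\le m$ and $j>r$. Such elements lie in $\Lie Q^1$, are killed by $\ell$, and cover $Q^1/Q^0$.
\end{proof}

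\subsection{The orbits that contribute}

\begin{lemma}\label{relevant}
Let $\sigma\in Y$.
\begin{enumerate}
\item[(a)] In a step of (I), if $\ell+\sum\beta_jb_j$ vanishes on the stabilizer of $\sigma$ in $R^+$, then $\sum\beta_j=0$.
\item[(b)] If $\ell$ vanishes on the stabilizer of $\sigma$ in $\RI$, then $\sigma$ preserves $L=E^n\otimes(d_1+d_2)$.
\item[(c)] If $\ell$ vanishes on the stabilizer of $\sigma$ in $Q^0$, then $\sigma\in J\cdot\sigma_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case the linear form is $\tr(\xi\,\cdot)$ on a Lie algebra $\mathfrak r$, and it vanishes on $\mathfrak r\cap\mathfrak{sp}(\sigma)$. So there is $A\in\xi+\mathfrak r^\perp$ orthogonal to $\mathfrak{sp}(\sigma)$, that is, self-adjoint for $\langle\,,\rangle_\sigma$. Whenever $z\prec z'$, the vectors $Az$ and $\xi z$ have the same $z'$-coefficient. Also $\langle x,A^ix\rangle=\langle A^ix,x\rangle=0$. So every cyclic subspace of $A$ is isotropic, and has dimension at most $n$.

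(a) Give $x_i$ degree $i$ and $y_j$ degree $j+k+1$. Then $\xi=\mathsf e\otimes1+\sum\beta_jE_{y_j,x_{j+k}}$ raises degrees by one, and $A-\xi$ does not raise them. So the leading term of $A^ix_1$ is $\xi^ix_1$. It contains $x_{i+1}$ for $i<n$, and it equals $(\sum\beta_j)y_{n-k}$ for $i=n$. If $\sum\beta_j\neq0$, the cyclic subspace of $x_1$ has dimension greater than $n$, a contradiction.

(b) Here $Ax_i\in x_{i+1}+\langle x_1,\dots,x_i\rangle$ for $i<n$. So $L$ lies in the cyclic subspace of $x_1$, and $(L,\sigma L)=0$. Since $L=L^\perp$, we get $\sigma L=L$.

(c) Here $Ax_i\in x_{i+1}+\langle x_1,\dots,x_i\rangle$ for $i<r$, and the same holds modulo $\sY$ for $i\ge r$. Also $A\sY\subset\sY+\langle x_1,\dots,x_{m+1}\rangle$. By induction,
$$A^{i-1}x_1\in x_i+\langle x_1,\dots,x_{i-1}\rangle\quad\text{for }i\le r,$$
and the same holds modulo $\sY$ for $r<i\le n$. These $n$ vectors span a Lagrangian $L_1$. In the dual basis, likewise,
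$$x_n^*A^{n-i}\in x_i^*+\langle x_{i+1}^*,\dots,x_n^*\rangle\quad\text{for }i>m,$$
and the same holds modulo $\sY^*$ for $i\le m$. The common kernel $L_2$ of these $n$ forms is the orthogonal of an $n$-dimensional cyclic subspace, so it is Lagrangian. It is the graph of a map $\sY\to\langle x_1,\dots,x_m\rangle$. Hence there is $q\in Q$ with $qx_i=A^{i-1}x_1$ and $q\sY=L_2$. Both $\sX$ and $\sY$ are Lagrangian for $q^{-1}\cdot\sigma$, and $U=GL(\sY)$ is transitive on the forms with this property.
\end{proof}

\section{Moving the geometric side}\label{sec:move}

For a group $R$ on which $\ell$ is a homomorphism, and $\Psi\in\Sc(Y(\A))$, put
$$\Theta_R(\Psi)=\int_{[R]}\sum_{\sigma\in Y(F)}\Psi(u\cdot\sigma)\psi(\ell(u))\,du.$$
This converges absolutely. An orbit contributes zero unless $\ell$ vanishes on its stabilizer. Locally, for $R$ in either chain, put
$$O_R(t,\Psi)=\int_{R\cap R_0}\Psi(u\cdot\sigma_t)\psi(\ell(u))\,du.$$
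Both functionals satisfy $\Lambda(u\Psi)=\psi(\ell(u))\Lambda(\Psi)$ for $u\in R$. For $O_R$ this is Lemma \ref{orbit}.

\begin{lemma}\label{exchange}
For each step $R,R^+$ and each place there is a relation $\Psi\to\Psi^+$ on $\Sc(Y)$ with the following properties.
\begin{enumerate}
\item[(a)] Every Schwartz function occurs as $\Psi$, and also as $\Psi^+$.
\item[(b)] At a good place, $\Psi\to\mathrm{vol}(C(\OO))\Psi$ for every $\UU(\OO)$-invariant $\Psi$.
\item[(c)] $O_R(t,\Psi)=O_{R^+}(t,\Psi^+)$.
\item[(d)] $\Theta_R(\otimes\Psi_v)=\Theta_{R^+}(\otimes\Psi_v^+)$, where $\Psi_v=\Psi_v^+=\one$ for almost all $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose polynomial sections $c\mapsto\dot c\in R$ and $b\mapsto\dot b\in R^+$, and a subspace $B_1\subset B$ in perfect duality with $C$. At a good place make these choices over $\OO$. Let $[c]$ be the operator $\psi(-\ell(\dot c))\dot c$, and define $[b]$ likewise. Write a Schwartz function $\xi:C\to\Sc(Y)$ as $\xi(c)=\int_{B_1}\hat\xi(b)\psi(\{c,b\})\,db$. The relation consists of the pairs
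$$\Psi=\int_{B_1}[b]\hat\xi(b)\,db,\qquad\Psi^+=\int_C[c]^{-1}\xi(c)\,dc.$$
For (a), take $\hat\xi(b)=\rho(b)[b]^{-1}\Psi$ or $\xi(c)=\rho(c)[c]\Psi^+$, with $\rho$ a test function of integral one. For (b), take $\xi=\one\otimes\Psi$.

Let $(\Lambda,\Lambda^+)$ be the pair of functionals in (c) or in (d). We claim that
\begin{equation}\label{eq:ex}
\Lambda(\Psi)=\int_C\Lambda^+([c]^{-1}\Psi)\,dc\qquad\text{for all }\Psi.
\end{equation}
In case (c) this is \eqref{eq:C} and Fubini's theorem. In case (d), expand $\Theta_{R^0}(\Psi)$ in a Fourier series along $[B]$. The terms are the sums $\Theta_{R^+}$ formed with $\ell+\beta$, where $\beta$ runs over the rational linear forms on $B$. Only the forms $\beta=\{c,\cdot\}$ with $c\in C(F)$ contribute. In (II) there are no others, and in (I) this is Lemma \ref{relevant}(a). Thus $\Theta_{R^0}(\Psi)=\sum_{c\in C(F)}\Theta_{R^+}([c]^{-1}\Psi)$. The series converges absolutely, and uniformly for compact families of translates of $\Psi$. Integration over $[C]$ gives \eqref{eq:ex}.

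By equivariance, $\Lambda^+\circ[c]^{-1}[b]=\psi(\{c,b\})\,\Lambda^+\circ[c]^{-1}$. So for a related pair \eqref{eq:ex} gives
$$\Lambda(\Psi)=\int_C\Lambda^+([c]^{-1}\xi(c))\,dc=\Lambda^+(\Psi^+).\qedhere$$
\end{proof}

\section{Computing the two ends}\label{sec:ends}

\subsection{The end of (I): sums over the quadratic field}

\begin{prop}\label{endI}
At each place there are a surjection $\alpha:\Sc(Y)\to\Sc(\XX)$ and a constant $c_{1,v}>0$ such that
$$O_{\RI}(t,\Psi)=c_{1,v}\Delta(t)^{1/2}O(t,\alpha\Psi).$$
At good places $\alpha\one$ is a positive multiple of $\one$. For almost all $v$ we have $\alpha\one=\one$ and $c_{1,v}=1$, and $\prod_vc_{1,v}=1$. Globally, $\Theta_{\RI}(\Psi)=I(\alpha\Psi)$.
\end{prop}

\begin{proof}
Let $P$ be the stabilizer of $L$, let $R_P$ be its unipotent radical, and let $p_L\in G$ be the action of $p\in P$ on $L$. Then $\RI$ is the preimage of $N'$, and $\psi(\ell(u))=\psi_{N'}(u_L)$ on it. Let $Y_1$ be the closed subvariety of those $\sigma$ that preserve $L$. The fibres of the restriction map $Y_1\to\XX$ are affine spaces under $\bigwedge^2(V/L)^*$, and $R_P$ is transitive on each of them. An element $p$ with $p_L\in H$ acts on the fibre $Y_\tau$ over $\tau$ with Jacobian $|\det p_L|_E^{(n-1)/2}$. Hence
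$$\alpha\Psi(p_L\tau p_L^{-1})=|\det p_L|_E^{(n-1)/2}\int_{Y_\tau}\Psi(p\cdot\sigma)\,d\sigma$$
is well defined. The map $\alpha$ is surjective, and
\begin{equation}\label{eq:alpha}
\alpha(p\Psi)=|\det p_L|_E^{(n-1)/2}\,p_L\,\alpha\Psi.
\end{equation}
At a good place $\alpha\one$ is $G(\OO)$-invariant, positive at $\tau$, and supported on the single orbit $\XX(\OO)$. This gives the statements on $\alpha\one$.

By Lemma \ref{relevant}(b), only $Y_1(F)$ contributes to $\Theta_{\RI}$. By the product formula, the adelic $\alpha$ integrates over each rational fibre with its Tamagawa measure. Unfolding the integral over $[R_P]$ therefore gives $I(\alpha\Psi)$.

The group $R_P\cap R_0$ acts freely on $\sigma_t$ and has the dimension of a fibre, so it is simply transitive on the fibre over $a_t$. Hence $\int_{R_P\cap R_0}\Psi(u\cdot\sigma_t)\,du=c(t)\,\alpha\Psi(a_t)$ with $c(t)>0$. Since $(\RI\cap R_0)/(R_P\cap R_0)=N'$, we get $O_{\RI}(t,\Psi)=c(t)O(t,\alpha\Psi)$.

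Embed $T'$ in $P\cap P_0$ by letting it also preserve $E^n\otimes(d_1-d_2)$. Then $t'\cdot\sigma_t=\sigma_{\Nm(t')t}$. The map $\Nm$ is surjective, so \eqref{eq:alpha} shows that $c(t)/c(1)$ is a positive character. For $t'\in T$ we have $\Nm(t')=t'^2$ and $|\det t'|_E=1$, and $t'$ acts on $R_P\cap R_0$ with modulus $\Delta(t')$. Thus $c(t'^2)=\Delta(t')c(1)$, and the character is $\Delta^{1/2}$. Finally $c_{1,v}=c(1)$ compares two factorizations of one Tamagawa measure. So these constants are almost all $1$ and have product $1$.
\end{proof}

\subsection{The end of (II): Kloosterman sums on $U$}

For $f\in\Sc(U)$ put $f_N(g)=\int_Nf(gu)\psi_N(u)\,du$, and let $\GG$ be the space of all $f_N$. By the Iwasawa decomposition, $\GG$ consists of the smooth functions that transform by $\psi_N^{-1}$ on the right and have compact support modulo $N$ (finite $v$), or decrease rapidly modulo $N$ with all left derivatives (infinite $v$).

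Let $\Omega$ be the space of functions $\phi$ on $Q$, Schwartz modulo $Q^1$, with $\phi(qu)=\psi(-\ell(u))\phi(q)$ for $u\in Q^1$. Left translation extends to a representation $\omega$ of $J$ on $\Omega$ such that
$$\omega(g)\phi(q)=\nu(t)\phi(g^{-1}qg)\qquad(g=tu\in TN).$$
For odd $n$, $\Omega$ is a line, $U$ acts trivially and $\nu=1$. For even $n$, $\omega$ is the Weil representation attached to $\psi$ and $\mu$, and $\nu(t)=\mu_T(t)|t_1\cdots t_m|_E^{1/2}$. Globally, $\theta(\phi)=\sum_{q\in Q(F)/Q^1(F)}\phi(q)$ is invariant under $J(F)$. See \cite{GR} for these facts. Define
$$\phi_\Psi(q)=\int_{Q^1/(Q\cap J_*)}\Psi(qu\cdot\sigma_*)\psi(\ell(u))\,du,\qquad\BB_\Psi(g)=\omega(g)\phi_{g^{-1}\Psi},\qquad\beta\Psi(g)=\BB_\Psi(g)(1).$$
Here $\phi_\Psi\in\Omega$ because $Q\cdot\sigma_*$ is closed. By Lemma \ref{stab}, $\phi_{u^{-1}\Psi}=\psi_N(u)^{-1}\omega(u)^{-1}\phi_\Psi$ for $u\in N$. Hence, for $u\in N$, $q\in Q$ and $h\in U$,
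\begin{equation}\label{eq:B}
\BB_\Psi(gu)=\psi_N(u)^{-1}\BB_\Psi(g),\qquad\BB_{q\Psi}(g)=\omega(q)\BB_\Psi(g),\qquad\BB_{h\Psi}(g)=\omega(h)\BB_\Psi(h^{-1}g).
\end{equation}

\begin{prop}\label{endII}
At each place $\beta$ maps $\Sc(Y)$ onto $\GG$. There is a constant $c_{2,v}\neq0$ such that, if $\beta\Psi=f_N$, then
$$O_{\RII}(t,\Psi)=c_{2,v}\,\mu_T(t)^{-1}\Delta(t)^{1/2}O(t,f).$$
At good places $\beta\one$ is a multiple of $\one_N$. For almost all $v$ we have $\beta\one=\one_N$ and $c_{2,v}=1$, and $\prod_vc_{2,v}=1$. Globally, $\Theta_{\RII}(\Psi)=K(f)$ if $\beta\Psi=f_N$.
\end{prop}

\begin{proof}
\emph{The image lies in $\GG$.} This needs proof because $J\cdot\sigma_*$ is not closed. Write $g=\kappa tu$ with $\kappa$ in a maximal compact subgroup. Since $t_i\overline{t_{i'}}=1$, the norms of $t$ and $t^{-1}$ are bounded by a polynomial in $\|t_1\|$ and the $\|t_{i+1}/t_i\|$.

Let $v$ be finite. By \eqref{eq:B}, the values of $\BB_\Psi$ are fixed by a compact open subgroup of $Q$. They therefore lie in a finite dimensional subspace of $\Omega$. So $\BB_\Psi$ is left invariant under an open subgroup of $U$. Together with the transformation rule under $N$, this bounds each $\|t_{i+1}/t_i\|$ on its support. The first statement of Lemma \ref{stab} bounds $\|t_1\|$. Hence $\BB_\Psi\in\Omega\otimes\GG$.

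Suppose $v$ is good and $\Psi=\one$. The $Q(\OO)$-invariants in $\Omega$ form a line, spanned by a function that is nonzero at $1$. The group $U(\OO)$ acts on this line by a character which is trivial on $T(\OO)N(\OO)$, and hence trivial. So $\beta\one$ is $U(\OO)$-invariant. The bounds above become $\|t_1\|\le1$ and $\|t_{i+1}/t_i\|\le1$, which force $t\in T(\OO)$. Thus $\beta\one=\phi_{\one}(1)\one_N$. The factor is $1$ for almost all $v$, since $Q^1\cdot\sigma_*$ is closed.

Let $v$ be infinite. We first show that
\begin{equation}\label{eq:bound}
|\beta\Psi(\kappa t)|\ll_{\Psi,M}\|t\|^{A}(1+\|t_1\|)^{-M},
\end{equation}
with $A$ independent of $\Psi$ and $M$. The topology of $\Omega$ is given by the sup norms of $\omega(\partial)\phi$, for $\partial$ in the enveloping algebra of $Q$. So by \eqref{eq:B} the left side is bounded by finitely many terms
$$|\nu(t)|\sup_q\int_{Q^1/(Q\cap J_*)}|\Psi'(tqu\cdot\sigma_*)|\,du,$$
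with $\Psi'$ in a bounded subset of $\Sc(Y)$. As $Q\cdot\sigma_*$ is closed, $\sup_q\int\|qu\cdot\sigma_*\|^{-M_0}du$ is finite for some $M_0$. Now use $|\Psi'(\sigma)|\ll\|\sigma\|^{-M-M_0}$, the inequality $\|\sigma\|\ll\|t\|^2\|t\cdot\sigma\|$, and the bound $\|tqu\cdot\sigma_*\|\gg1+\|t_1\|$ from Lemma \ref{stab}. This proves \eqref{eq:bound}.

The algebra $\Lie U$ acts on $\Omega$ through the enveloping algebra of $Q$. So by \eqref{eq:B} every left derivative of $\beta\Psi$ is again in the image of $\beta$, and satisfies \eqref{eq:bound}. Differentiation along the $\kappa$-conjugate of a simple root vector multiplies $\beta\Psi(\kappa t)$ by a linear form in $t_{i+1}/t_i$, and these forms control $\|t_{i+1}/t_i\|$. We may therefore insert $\prod_i(1+\|t_{i+1}/t_i\|)^{-M}$ on the right of \eqref{eq:bound}. Hence $\beta\Psi\in\GG$.

\emph{Surjectivity.} On $\Sc(J/J_*)$, the map sending $\Psi$ to the function $gq\mapsto\phi_{g^{-1}\Psi}(q)$ is integration against $\psi\circ\ell$ over the fibres of $J/J_*\to J/\RII$. So it is onto the Schwartz functions on $J$ that transform under $\RII$ by $\psi(-\ell)$. As $\omega$ has moderate growth, these include $gq\mapsto f_N(g)(\omega(g)^{-1}\phi)(q)$ for all $f$ and $\phi$. Take $\phi(1)=1$ and extend $\Psi$ to $Y$.

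\emph{The global sum.} By Lemmas \ref{relevant}(c) and \ref{stab}, the points contributing to $\Theta_{Q^0}$ form the disjoint sets $Q(F)g\cdot\sigma_*$, for $g\in U(F)/N(F)$. The $Q^0(F)$-orbits in such a set are indexed by $Q(F)/Q^1(F)$. So the set contributes $\theta(\phi_{g^{-1}\Psi})=\theta(\BB_\Psi(g))$. Integration over $[Q^1/Q^0]$ keeps only the term $q=1$ of $\theta$. Hence
\begin{equation}\label{eq:contrib}
\text{the set }Q(F)g\cdot\sigma_*\text{ contributes }\beta\Psi(g)\text{ to }\Theta_{Q^1}(\Psi).
\end{equation}
A last integration gives $\Theta_{\RII}(\Psi)=\int_{[N]}\sum_gf_N(ug)\psi_N(u)\,du=K(f)$.

\emph{The Kloosterman integrals.} The stabilizer of $\sigma_t$ in $Q$ is the conjugate of $Q\cap J_*$ by $a_t\tau$. For even $n$ it therefore covers a Lagrangian complementary to $E^m$. So $Q\cdot\sigma_t=Q^1\cdot\sigma_t$ for all $n$. By the proof of Lemma \ref{orbit}, $Q^1\cap R_0$ is simply transitive on this orbit. The functional $\Psi\mapsto\beta\Psi(a_t\tau)$ is a nonzero $(Q^1,\psi\circ\ell)$-equivariant distribution on it. Therefore
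\begin{equation}\label{eq:inner}
\int_{Q^1\cap R_0}\Psi(q\cdot\sigma_t)\psi(\ell(q))\,dq=c(t)\,\beta\Psi(a_t\tau),\qquad c(t)\ne0.
\end{equation}
The element $t\in U$ acts on $\Lie(Q^1\cap R_0)$ with determinant $\prod_jt_j^{\,n+1-j-\lambda_j}$, of absolute value $\Delta(t)^{1/2}|\nu(t)|$. Also $\sigma_t=t\cdot\sigma_1$ and $\beta\Psi(tg)=\nu(t)\beta(t^{-1}\Psi)(g)$. Hence $c(t)=c_{2,v}\mu_T(t)^{-1}\Delta(t)^{1/2}$ with $c_{2,v}=c(1)$. Now apply \eqref{eq:inner} to $u^{-1}\Psi$, and integrate over $u\in N$ against $\psi_N$. This gives the stated formula.

For $\Psi=\one$ and $t=1$, the integral in \eqref{eq:inner} and $\beta\Psi(a_1\tau)$ both equal $1$ for almost all $v$. Finally, the contribution of $Q(F)\cdot\sigma_1$ to $\Theta_{Q^1}$ unfolds to the adelic version of the left side of \eqref{eq:inner}. Comparison with \eqref{eq:contrib} gives $\prod c_{2,v}=1$.
\end{proof}

\subsection{From one end to the other}\label{sec:link}
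Start with $\Psi_0\in\Sc(Y)$. Apply Lemma \ref{exchange} along the two chains to reach functions $\Psi_{\rm I}$ and $\Psi_{\rm II}$. We call $\Phi$ and $f$ \emph{linked} if, for some such functions,
$$\Phi=\alpha\Psi_{\rm I},\qquad f_N=(c_{2,v}/c_{1,v})\,\beta\Psi_{\rm II}.$$
Lemma \ref{exchange} and the last two propositions give the following.

\begin{prop}\label{linked}
At each place, every $\Phi$ is linked to some $f$, and every $f$ to some $\Phi$. Linked functions match. For almost all $v$, $\one$ is linked to $\one$. If $\Phi_v$ and $f_v$ are linked for all $v$, then $I(\otimes\Phi_v)=K(\otimes f_v)$.
\end{prop}

\section{Hecke algebra}\label{sec:hecke}

\begin{prop}\label{hecke}
At a good place, $h*\one$ is linked to $b(h)$ for every $h\in\HH(G)$.
\end{prop}

Let $z$ lie in the Bernstein centre of $\UU$. Write $z(\chi')$ for the scalar by which it acts on the normalized principal series of a character $\chi'$ of $T'\subset\UU$. Define $h_z\in\HH(G)$ by $\hat h_z(\chi')=z(\chi'|\det|_E^{-1/2})$.

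\begin{lemma}\label{central}
We have $\alpha(z\one)=h_z*\alpha\one$ and $\beta(z\one)=b(h_z)*\beta\one$.
\end{lemma}

\begin{proof}
On $\one$, the element $z$ acts through a spherical function. The modulus character of $P$ is $|\det|_E^n$. So the first identity follows from \eqref{eq:alpha} and the Iwasawa decomposition.

For the second, consider the $(Q^0,\psi\circ\ell)$-coinvariants of $\Sc(Y)$. By Lemma \ref{relevant}(c), no orbit outside the locally closed set $J\cdot\sigma_*$ carries an equivariant distribution. The coinvariants of a locally closed union of such orbits vanish \cite[Theorem 6.9]{BZ}. By exactness, the coinvariants of $\Sc(Y)$ are those of $\Sc(J/J_*)$. They are therefore compactly induced from $\RII$, and $\BB$ identifies them with $\Omega\otimes\GG$. The action of $z$ commutes with $J$, and $\Omega$ is irreducible under $Q$. So $z$ acts as $1\otimes z_U$ with $z_U\in\mathrm{End}_U(\GG)$, and $\beta(z\Psi)=z_U\beta\Psi$.

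Let $\chi=\chi_0\Delta^{-A}$ be unramified, with $A$ large in terms of $\chi_0$. Put
$$\Lambda_\chi(f_N)=\int_T\int_Nf_N(ua_t\tau)\,\chi(t)\Delta(t)^{-1/2}\,du\,dt.$$
On the open cell of $U$, and on that of $Y$, the function $\Delta(t)^{-1}=\prod_{i<n}|t_1\cdots t_i|_E^{-1}$ is the product of the absolute values of the corner minors, or of the Pfaffians. So this integral and those below converge absolutely. The terms with $t\in T(\OO)$ dominate as $A\to\infty$, so $\Lambda_\chi(\one_N)\neq0$. By Frobenius reciprocity, $\Lambda_\chi$ defines a map from $\GG$ to the principal series of $\chi$. Such maps form a line, by uniqueness of Whittaker functionals on principal series \cite{CS}. Hence $\Lambda_\chi\circ z_U=e(\chi)\Lambda_\chi$ for a scalar $e(\chi)$, which we now compute.

Let $\ell_1$ be the sum of the entries at the positions $(x_i,x_{i+1})$. In chain (II) it gives the same pairings as $\ell$, and it vanishes on the stabilizers in Lemma \ref{orbit}. So Lemma \ref{exchange}(a),(c) hold with $\ell_1$ in place of $\ell$, and the relation is preserved by $z$. Suppose that it carries $\Psi$ to $\Psi_{\rm II}$. By \eqref{eq:inner},
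$$c_{2,v}\Lambda_\chi(\beta\Psi_{\rm II})=\int_T\int_{R_0}\Psi(u\cdot\sigma_t)\,\psi(\ell_1(u))\,(\chi\mu_T\Delta^{-1})(t)\,du\,dt.$$
The right side is thus an eigenfunctional of $z$ with eigenvalue $e(\chi)$. So are its translates by $s\otimes1$, for $s\in T$. Up to a scalar, such a translation replaces $\ell_1(u)$ by $\ell_1(sus^{-1})$. Let all the ratios $s_i/s_{i+1}$ tend to zero. By dominated convergence,
$$\Lambda_0(\Psi)=\int_T\int_{R_0}\Psi(u\cdot\sigma_t)\,(\chi\mu_T\Delta^{-1})(t)\,du\,dt$$
has the same eigenvalue.

The functional $\Lambda_0$ is nonzero and $P_0$-equivariant. Indeed, let $\mathrm d(p)\in T$ list the determinants of the diagonal $2\times2$ blocks of $p\in P_0$. The Levi part of $p$ sends $\sigma_t$ to $\sigma_{\mathrm d(p)t}$, and the modulus character of $P_0$ is $\Delta^2\circ\mathrm d$. So $\Lambda_0$ gives a nonzero map from $\Sc(Y)$ to the representation induced, with normalization, from $(\chi\mu_T)\circ\mathrm d$. Since $\mathrm d=\Nm$ on $T'$, this embeds in the principal series of $((\chi\mu_T)\circ\Nm)|\det|_E^{-1/2}$. Therefore $e(\chi)=\widehat{b(h_z)}(\chi)$.

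The $U(\OO)$-invariants in $\GG$ form a free $\HH(U)$-module generated by $\one_N$, by the Casselman-Shalika formula \cite{CS}. Write $z_U\one_N=h'*\one_N$. Then $\hat h'(\chi)=e(\chi)$ on a Zariski dense set of $\chi$, so $h'=b(h_z)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hecke}]
Take $\Psi_0=z\one$. By Lemmas \ref{exchange}(b) and \ref{central}, $h_z*\one$ is linked to $c\,b(h_z)$, with $c$ independent of $z$. For $z=1$, both unit functions have $O(1,\one)=1$, so $c=1$.

The map $z\mapsto b(h_z)$ is onto. To see this, let $\zeta_1,\dots,\zeta_n$ be the Satake parameters of $(\chi\mu_T)\circ\Nm$ at a place of $E$ above $v$, of norm $q$. The power sums $\sum\zeta_i^k$, $k\in\mathbb Z$, generate $\HH(U)$. The $k$-th power sum for $\UU$ maps to $(q^{k/2}+q^{-k/2})\sum\zeta_i^k$.

It remains to show that $b(h)=0$ implies $h*\one=0$. Almost every representation $\Pi$ in the Plancherel decomposition of $L^2(\XX)$ has a nonzero $H$-invariant functional \cite{B}. Such a $\Pi$ is conjugate self-dual \cite{F2}, and its central character is trivial on $F_v^\times$. Suppose $\Pi$ is unramified. At an inert place its Satake parameters are then stable under inversion and have product one. At a split place it is $\pi\otimes\pi^\vee$. In both cases its parameter has the form $(\chi\mu_T)\circ\Nm$. So $h$ acts by zero on $L^2(\XX)$.
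\end{proof}

\section{Putting the pieces together}\label{sec:all}

\subsection{Proof of \eqref{eq:main}}
Define $\Phi$ by \eqref{eq:Phi}, and choose $f_v$ linked to $\Phi_v$. By Proposition \ref{hecke} we may take $f_v=b(f'_v)$ whenever $v\notin S$ is good and $f'_v$ is spherical. Propositions \ref{residue} and \ref{linked} give
$$A_X(\varphi)=I(\Phi)+O(X^{-M})=K(f)+O(X^{-M}).$$

\subsection{Proof of Theorem \ref{comp}}
Parts (a) and (b) are contained in Propositions \ref{linked} and \ref{hecke}, and so is (c) for linked functions. This is all that Theorem \ref{main} uses. Call a double coset $N\gamma N$ \emph{relevant} if $\psi_N\otimes\psi_N$ is trivial on its stabilizer. The sum $K(f)$ is a sum, over relevant double cosets, of products of local integrals. So (c) in general follows from the next lemma. Its proof uses a local Kuznetsov formula, and is close to the argument by which Lapid and Mao, following Ichino and Zhang, show that Bessel functions are nonzero.

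\begin{lemma}
If $f\in\Sc(U)$ and $O(t,f)=0$ for all $t$, then the integral of $f$ against $\psi_N\otimes\psi_N$ over every relevant double coset is zero.
\end{lemma}

\begin{proof}
We first show that $\int_Nf\psi_N=0$. The argument applies to any quasi-split group in place of $U$. For $\rho\in C_c^\infty(T)$ put $\vartheta(u)=\int_T\rho(s)\Delta(s)\overline{\psi_N}(sus^{-1})\,ds$. We use the Whittaker-Plancherel theorem in the following form; see \cite[\S2.14]{BP}, and also \cite[\S6.3]{SV} and \cite[\S2]{LM}. The function $\Xi\vartheta$ is integrable on $N$, where $\Xi$ is Harish-Chandra's function. Each irreducible tempered $\pi$ has a Whittaker distribution vector $l_\pi$, possibly zero, such that for smooth $x$
$$\int_N\langle\pi(u)x,x\rangle\vartheta(u)\,du=\int_T\rho(s)|\langle\pi(s)x,l_\pi\rangle|^2ds.$$
Finally, $\int_Nf\psi_N=\int J_\pi(f)\,d\pi$, where $J_\pi(f)=\langle\pi(f)l_\pi,l_\pi\rangle$ and $d\pi$ is the Plancherel measure.

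The last formula gives $\langle uf_N,f_N\rangle_{L^2(U/N)}=\int\langle\pi(u)\pi(f)l_\pi,\pi(f)l_\pi\rangle\,d\pi$. Integrate this against $\vartheta$, computing the left side on the open cell. The representation $L^2(U/N)$ is tempered, so the bound of \cite{CHH} for matrix coefficients in terms of $\Xi$ justifies the interchanges on both sides. Since $\rho$ is arbitrary, we obtain, for a suitable Haar measure on $T$,
$$\int_T|O(t,sf)|^2\Delta(t)^{-1}dt=\int|J_\pi(sf)|^2d\pi\qquad\text{for almost all }s\in T.$$
Both sides are locally integrable in $s$. They are also continuous. This is clear at finite places. At infinite places it follows from Sobolev's inequality and dominated convergence, because the same local integrability holds for the derivatives of $f$. Taking $s=1$ gives $J_\pi(f)=0$ almost everywhere, and so $\int_Nf\psi_N=0$.

A general relevant double coset contains a block antidiagonal matrix $\gamma$ with scalar blocks. Let $M_1N_1$ and $M_2N_2$ be the standard parabolic subgroups given by its row and column blocks. Put
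$$f_\gamma(x)=\int_{N_1\times N_2}f(u_1\gamma xu_2)\psi_N(u_1u_2)\,du_1du_2\qquad(x\in M_2^{\rm der}).$$
The set $N_1\gamma M_2^{\rm der}N_2$ is a level set of corner minors, so it is closed and $f_\gamma$ is Schwartz. The Kloosterman integrals of $f_\gamma$ on the open cell are among the $O(t,f)$, so they vanish. By the first part $\int_{N\cap M_2}f_\gamma\psi_N=0$, and this is the integral over $N\gamma N$.
\end{proof}

\section{The continuous spectrum}\label{sec:cont}

The operator $\flat$ commutes with spectral projections, and $\varphi_{\rm cusp}=\sum\varphi_\Pi$ in $\Sc[G]$. So by Proposition \ref{residue}, part (1) of Theorem \ref{main} follows from
\begin{equation}\label{eq:atom}
\PP(\varphi_\Pi^\flat)=\sum_{\pi\mapsto\Pi}K_\pi(f).
\end{equation}
Part (2) then follows by subtraction from \eqref{eq:main}.

Choose a finite set $S'\supset S$ outside which $v$ is good, $f'_v=\one$ and $\Pi_v$ is unramified. Let $\HH$ be the spherical Hecke algebra of $G$ outside $S'$. By \eqref{eq:Phi} and Propositions \ref{linked} and \ref{hecke},
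\begin{equation}\label{eq:meas}
\PP(\varphi^\flat_{f'*h})=K(f*b(h))\qquad(h\in\HH).
\end{equation}
Let $\mathfrak C$ be the compact space of $*$-characters $c$ of $\HH$ with $|c(h)|\le\|h\|_1+\|b(h)\|_1$. We show that each side of \eqref{eq:meas} is the integral of $c(h)$ against a finite complex measure on $\mathfrak C$. The two measures then agree, by the Stone-Weierstrass theorem. We compare their masses at the character $c_\Pi$ of $\Pi$.

For the left side we use the main theorem of Chaudouard \cite{Ch}. It expands the $H$-period of the automorphic kernel of a Schwartz function on $G(\A)$, taken in one variable. The expansion is a sum of integrals of relative characters, attached to representations unitarily induced from the discrete spectra of Levi subgroups. It converges absolutely, with a bound that is locally uniform in the other variable. The term of a cuspidal representation of $G$ is the period of its part of the kernel. Integrating the other variable over the compact set $[N']$, we get a finite measure on $\mathfrak C$. By the classification theorem of Jacquet and Shalika \cite{JS}, no representation in the expansion other than $\Pi$ has the character $c_\Pi$. So the mass at $c_\Pi$ is $\PP(\varphi_\Pi^\flat)$.

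For the right side, use the Dixmier-Malliavin theorem to write $f$ as a finite sum of convolutions of functions that equal $\one$ outside $S'$. Then $K(f*b(h))$ is a finite sum of inner products $\langle\mathsf R(b(h))\phi_1,\phi_2\rangle$ of Poincar\'e series in $L^2([U])$. By the spectral theorem it is given by a finite measure, and $\sum_\pi|K_\pi(f)|<\infty$. The continuous spectrum gives no point masses, because in each Eisenstein family a given Satake parameter occurs at only countably many points. So the mass at $c_\Pi$ is the sum of $K_\pi(f)$ over the discrete $\pi$ that correspond to $\Pi$ at all places outside $S'$. Letting $S'$ grow gives \eqref{eq:atom}, and Theorem \ref{main} is proved.

\begin{remark}
For $v\in S$ the function $f_v$ is given by a finite sequence of integral operators and extensions of Schwartz functions. We have not reduced it to a closed formula like the Bessel convolution of \cite{H1}. By Theorem \ref{comp}(c), any function matching the $\Phi_v$ of \eqref{eq:Phi} may be used in its place.
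\end{remark}

\end{document}
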